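\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\sT}{\mathsf T}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{\Large\bf Directional quantum chaos and the many-orbital Hatano--Nelson model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Efetov predicted that a disordered metal in a weak imaginary vector potential has the local eigenvalue statistics of weakly non-symmetric real Gaussian matrices, whose correlations were computed by Forrester and Nagao. We prove this for the Hatano--Nelson Hamiltonian on a $d$-dimensional torus of side $L$, with $W$ orbitals per site and Lorentzian disorder. The result holds at every fixed energy, with the predicted value of the parameter, once $W\ge L\log^5L$ for $d=1$, $W\ge\log^6L$ for $d=2$, and $W\ge\log^5L$ for $d\ge3$. It gives an explicit limit for the fraction of real eigenvalues, and it gives GOE statistics when the vector potential is absent. The proof rests on Ohm's law for general networks of chaotic cavities, which we obtain by closing the cavities one at a time in a random order.
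\end{abstract}

\section{Introduction}

When a small anti-symmetric part is added to a large real symmetric random matrix, neighbouring eigenvalues collide and leave the real axis in conjugate pairs. For Gaussian matrices the outcome is known exactly. Forrester and Nagao \cite{FN08} wrote the correlations as Pfaffians, and in the limit of weak asymmetry they found a family of point processes with one parameter $\alpha$. The proportion of real points is
\begin{equation}\label{p}
p(\alpha)=\int_0^1e^{-\alpha^2u^2}\,du .
\end{equation}

The physical interest of this family comes from a problem whose anti-symmetric part is not random at all. Hatano and Nelson \cite{HN96} described the depinning of flux lines by a particle moving in a random potential and a constant imaginary vector potential $g$. Efetov \cite{Ef97} reduced their model, non-rigorously, to the same sigma model that governs weakly non-symmetric matrices. For a sample with diffusion constant $\mathcal D$ and mean level spacing $\delta$ he obtained (\ref{p}) with
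\begin{equation}\label{ef}
\alpha^2=2\pi\mathcal D|g|^2/\delta .
\end{equation}
This theory of directional quantum chaos is the motivation given in \cite{FN08}.

Rigorous work on weak asymmetry has dealt with mean field matrices. The real eigenvalues of the Gaussian ensemble are counted in \cite{BKLL23}. Universality was argued for in \cite{FKS98}, and proved for classes of complex matrices in \cite{ACV18,Os23}. For the Hatano--Nelson model there is a complete theory of the single chain \cite{GK98}, but the chain has no metallic regime. We know of no proof of (\ref{ef}) for a spatially extended system.

One obstacle is that the case $g=0$ is already the problem of GOE statistics for a disordered lattice. Consider a torus of side $L$ with $W$ orbitals per site, as in Wegner's model \cite{We79}. For band matrices of this kind, bulk universality is known when $W\ge L^{1+\epsilon}$ in dimension one \cite{YY25,ER25}, and when $W\ge L^\epsilon$ in higher dimensions \cite{DYYY2,DYYY3}. Strongly non-Hermitian block band matrices are studied in \cite{Ha26}. The preprints \cite{OA26} announce absolutely continuous spectrum for the Anderson model in $d\ge3$, and GOE statistics on regular graphs. None of these results is used below.

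We take the disorder at each site from the Lorentzian ensemble \cite{Br95}. This is the matrix form of Lloyd's Cauchy disorder \cite{Ll69}, which was applied to the Hatano--Nelson chain in \cite{BZ98}. Our assumption is
\begin{equation}\label{W}
W\ge r_L\log^5L,\qquad r_L=L\ \ (d=1),\qquad r_L=\log L\ \ (d=2),\qquad r_L=1\ \ (d\ge3).
\end{equation}
The largest classical resistance between two sites is of order $r_L/W$, so (\ref{W}) asks only that the sample be a good conductor, with a logarithmic margin. Under (\ref{W}) we prove that the eigenvalues near any fixed energy converge to the process of \cite{FN08}, with $\alpha$ given by (\ref{ef}) (Theorem \ref{main}). The Lorentzian law is used in an essential way, and we make no claim for Gaussian disorder or for bounded $W$.

The proof regards each site as a chaotic cavity. If every cavity is replaced by a reservoir drawing no net current, that is by a voltage probe in the sense of B\"uttiker \cite{Bu86}, the sample becomes a resistor network. We put the cavities back one at a time. Each step changes the conductance by a small multiple of the power dissipated at the site concerned. When $k$ sites remain and the next is chosen at random, its mean share of the power is $O(1/k)$. The errors therefore add up to only a logarithm of the volume.

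Section 2 defines the model and passes to scattering matrices. The effect of closing one cavity is estimated in Section 3. In Section 4 these estimates are iterated, giving Ohm's law (Theorem \ref{ohm}) and a reduction of the eigenvalue problem to a single site. Section 5 solves the single site problem and deduces the results on eigenvalues.

\section{Definition of the model and its scattering matrix}

The operator, Hilbert--Schmidt and trace norms are written $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{The Hamiltonian and the limiting process}

A real symmetric $W\times W$ matrix $V$ is \emph{Lorentzian} if its density is proportional to $\det(1+V^2)^{-(W+1)/2}$. We use two classical facts \cite{Hua63,Br95}. A principal submatrix of $V$ is again Lorentzian. The matrix $U=(V-i)(V+i)^{-1}$ belongs to the circular orthogonal ensemble (COE), meaning that it has the law of $QQ^T$ with $Q$ Haar unitary.

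Fix $d\ge1$ and $\lambda>0$. For $g\in\mathbb R^d$ define $H$ on functions $\psi:(\mathbb Z/L\mathbb Z)^d\to\mathbb C^W$ by
\begin{equation}\label{H}
(H\psi)_x=\sum_{j=1}^d\big(e^{g_j}\psi_{x+\mathbf e_j}+e^{-g_j}\psi_{x-\mathbf e_j}\big)+\lambda V_x\psi_x ,
\end{equation}
where the $V_x$ are independent Lorentzian matrices. Thus $H$ is a real matrix of size $N=WL^d$. With $\varepsilon(k)=2\sum_j\cos k_j$, and $dk$ the uniform probability measure on $[-\pi,\pi]^d$, put
\begin{equation}\label{drude}
\varrho(E)=\frac1\pi\int\frac{\lambda\,dk}{(\varepsilon(k)-E)^2+\lambda^2},\qquad
\sigma(E)=\int\frac{8\lambda^2\sin^2k_1\,dk}{((\varepsilon(k)-E)^2+\lambda^2)^2}.
\end{equation}
These are the density of states and the Drude conductivity per orbital. Since $\delta=1/(N\varrho)$, and $\sigma=2\pi\varrho\mathcal D$ by the Einstein relation, (\ref{ef}) reads $\alpha^2=N|g|^2\sigma(E)$.

The reference ensemble consists of the matrices of even size $M$
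\begin{equation}\label{X}
X=\sqrt{1+\tau}\,X_{\rm s}+\sqrt{1-\tau}\,X_{\rm a},\qquad \tau=1-\alpha^2/M .
\end{equation}
Here $X_{\rm s}$ is a GOE matrix and $X_{\rm a}$ is an independent anti-symmetric Gaussian matrix, both with off-diagonal variance $1/2$. Let $\mathcal F_\alpha$ be the limit in distribution of the eigenvalues of $\sqrt MX/\pi$; its existence also follows from Proposition \ref{last}. The process $\mathcal F_0$ is the GOE bulk process of unit density.

By \cite[\S5.4]{FN08}, the correlation functions of the real eigenvalues and those of the complex eigenvalues converge to Pfaffians. The convergence is locally uniform, as are the Hermite asymptotics from which it is derived. For the real points the entries are formed from the kernel $\int_0^1e^{-\alpha^2u^2}\cos\pi u(x-y)\,du$, its derivative, its integral and $\frac12{\rm sgn}(y-x)$. The density of complex points at $x+iy$ is
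\begin{equation}\label{cd}
\pi\,{\rm erfc}(\pi|y|/\alpha)\int_0^1ue^{-\alpha^2u^2}\sinh(2\pi u|y|)\,du .
\end{equation}
We need three consequences.
\begin{itemize}
\item[(F1)] The real points of $\mathcal F_\alpha$ are almost surely simple, and are limits of real eigenvalues only. Indeed the correlations are locally bounded uniformly in $M$. In a bounded set, the chance of two real eigenvalues within distance $\epsilon$, or of a complex one within $\epsilon$ of the axis, is therefore $O(\epsilon)$.
\item[(F2)] The number of real points in $[0,T]$ has mean $p(\alpha)T$ and variance $o(T^2)$, since the kernel and its derivative decay while its integral is bounded.
\item[(F3)] There are on average $1-p(\alpha)$ non-real points per unit length, as is seen by integrating (\ref{cd}) over $y$.
\end{itemize}

\subsection{Scattering matrices and conductances}

Let $H^0_g$ be the hopping part of (\ref{H}), and let $s(t)=(t-i\lambda)/(t+i\lambda)$. With $V=\bigoplus V_x$ and $\mathcal U=(V-i)(V+i)^{-1}$ we have
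\begin{equation}\label{sec}
1-\mathcal U\,s(H_g^0-z)=2i\,(V+i)^{-1}(H-z)(H_g^0-z+i\lambda)^{-1}.
\end{equation}
For small $g$, the eigenvalues near the real axis are thus the zeros of $\det(1-\mathcal Us(H^0_g-z))$. The blocks of $\mathcal U$ are independent COE matrices, and $s(H_0^0-E)$ is symmetric and unitary for real $E$.

More generally, let $S$ be any symmetric unitary matrix whose indices are partitioned into \emph{sites}. Write $P_x$ for the projection onto site $x$. The \emph{conductances}, the Dirichlet form and the largest resistance of $S$ are
\[
\kappa_{xy}=\|P_xSP_y\|_2^2=\kappa_{yx},\qquad
\cE(\phi)=\frac12\sum_{x,y}\kappa_{xy}(\phi_x-\phi_y)^2,\qquad
R=\max_{x,y}\sup_\phi\frac{(\phi_x-\phi_y)^2}{\cE(\phi)} .
\]
Here $\phi$ is a real function on the sites, which we identify with the matrix $\sum\phi_xP_x$. For a function $v$ on a set of sites $\cB$, put
\[
\cC(v)=\min\{\cE(\phi):\ \phi=v\text{ on }\cB\}.
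\]

To \emph{close} a set of sites with a symmetric unitary $U$ is to replace $S$ by
\begin{equation}\label{close}
S'=S_{11}+S_{12}(U^*-S_{22})^{-1}S_{21},
\end{equation}
where the index 2 refers to that set. The same formula is used when $S$ is not unitary. As with any Schur complement, sites may be closed in stages and in any order. For COE blocks the inverse exists almost surely, because $e^{i\theta}U$ has the law of $U$.

\subsection{Subdivision of the sites}

Suppose that $S$ has size $N$ and that all sites have dimension $W$. Fix $c_0>0$. We call $S$ \emph{metallic} if, for an integer $m$,
\begin{equation}\label{metal}
c_0\log^5N\le m\le W,\qquad R\le1/(c_0m),\qquad \kappa_{xx}\le(1-c_0)W\ \text{ for all }x .
\end{equation}
Throughout, $N$ is large. Note that $e^{-cm^{1/4}}$ is smaller than any power of $1/N$, and that $m^{-1/4}\log N\to0$.

It is convenient to make the sites of dimension about $m$. Cut each site $x$ into smaller sites $(x,i)$ of dimensions $m_i\in[m,2m]$. If $Q_x$ is Haar unitary and the $U_{x,i}$ are independent COE matrices, then $Q_x(\bigoplus_iU_{x,i})Q_x^T$ is a COE matrix. We may therefore replace $S$ by $Q^TSQ$, with $Q=\bigoplus Q_x$, and close the small sites independently.

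\begin{lemma}\label{sub}
Let $S$ be metallic. With probability at least $1-e^{-c\sqrt m}$, the subdivided matrix $Q^TSQ$ has $R\le C/m$, and subdivision changes every $\cC(v)$ by a factor $1+O(m^{-1/4})$.
\end{lemma}

\begin{proof}
Put $\pi_i=m_i/W$. The squared length of $m_i$ coordinates of a uniform unit vector in $\mathbb C^W$ is a beta variable. It equals $(1+O(m^{-1/4}))\pi_i$ outside an event of probability $Ce^{-c\sqrt m}$. Apply this to the singular vectors of each block, first for $Q_x$ and then for $Q_y$. A union bound gives $\kappa_{(x,i),(y,j)}=(1+O(m^{-1/4}))\pi_i\pi_j\kappa_{xy}$ for all $x\ne y$. With $\bar\phi_x=\sum_i\pi_i\phi_{x,i}$,
\[
\frac12\sum_{x\ne y}\sum_{i,j}\pi_i\pi_j\kappa_{xy}(\phi_{x,i}-\phi_{y,j})^2
=\cE(\bar\phi)+\sum_{x,i}(W-\kappa_{xx})\pi_i(\phi_{x,i}-\bar\phi_x)^2 ,
\]
and $(W-\kappa_{xx})\pi_i\ge c_0m$. The terms with $x=y$ in the new form are non-negative, and they vanish when $\phi=\bar\phi$. Both claims follow.
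\end{proof}

\section{Closing a single site}

In this section $S$ is a symmetric unitary matrix of size at most $N$, and
\begin{equation}\label{stand}
m\ge c_0\log^5N,\qquad\text{all sites have dimension in }[m,2m],\qquad R\le C_0/m .
\end{equation}
Constants depend only on $c_0$ and $C_0$. One site $o$ is called the root. We close a site $x\ne o$, of dimension $M$, with a COE matrix $U$. Primes refer to the resulting matrix $S'$.

Put $P=P_x$ and $P^\perp=1-P$, and define
\[
D=PSP,\qquad F=(U^*-D)^{-1},\qquad \Xi=FS,\qquad \Psi=(1+\Xi)P^\perp .
\]
The inverse is taken on site $x$, and matrices on a subspace are extended by zero. Observe that
\begin{equation}\label{gam}
M-\|D\|_2^2=\sum_{y\ne x}\kappa_{xy}\ge1/R\ge cM .
\end{equation}

\subsection{Algebraic identities}

For a real function $\phi$ put $J_\phi=\phi-S^*\phi S$. The bilinear form associated with $\cE$ is $\cE(\phi,\psi)=\Tr\phi J_\psi$.

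\begin{lemma}\label{alg}
The matrix $S'$ is symmetric and unitary, and
\begin{equation}\label{ward}
\Psi\Psi^*=1+\Xi+\Xi^*,\qquad \Psi^*J_\phi\Psi=J'_\phi .
\end{equation}
If $1-\Xi J$ is invertible, then closing $x$ in $\tilde S=S(1+J)$ gives $S'(1+J')$, where
\begin{equation}\label{J}
J'=\Psi^*J(1-\Xi J)^{-1}\Psi .
\end{equation}
If $SJ$ is anti-symmetric, then so is $S'\Psi^*J\Psi$.
\end{lemma}

\begin{proof}
We have $(1-US)^{-1}=1+\Xi$ and $P^\perp=1-US(US)^*$. Hence $\Psi\Psi^*=(1+\Xi)(1+\Xi^*)-\Xi\Xi^*$, which is the first identity. Next, $\Psi=P^\perp+P\Psi$ and $S\Psi=S'+U^*P\Psi$. In $\Psi^*\phi\Psi-(S\Psi)^*\phi S\Psi$ the contributions of site $x$ therefore cancel. This gives the second identity, and $\phi=1$ gives unitarity.

Since $1-U\tilde S=(1-US)(1-\Xi J)$, the analogue of $\Psi$ for $\tilde S$ is $\tilde\Psi=(1-\Xi J)^{-1}\Psi$. The same cancellation shows that $(S\Psi)^*\tilde S\tilde\Psi-\Psi^*\tilde\Psi=S'^*\tilde S'-P^\perp$, which is (\ref{J}). Finally, the map (\ref{close}) commutes with transposition. So $S'$ is symmetric, and the derivative $SJ\mapsto S'\Psi^*J\Psi$ of that map preserves anti-symmetry.
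\end{proof}

\subsection{Averages over the cavity}

We use concentration on the unitary group \cite{MM13}. If $f(U)$ is $\ell$-Lipschitz for $\|\cdot\|_2$, then
\begin{equation}\label{conc}
\mathbb P(|f-\E f|>t)\le Ce^{-cMt^2/\ell^2}.
\end{equation}
A function which is $\ell$-Lipschitz only on an event $\Omega$ can be extended from it. Its variance conditional on $\Omega$ is thus at most $C\ell^2/M$ when $\mathbb P(\Omega)\ge1/2$. On $\{\|F\|\le\Lambda\}$ the map $U\mapsto F$ is $\Lambda^2$-Lipschitz, by the resolvent identity.

The last bound in the next lemma is a rough form of the Hauser--Feshbach formula for a cavity with non-ideal leads (compare \cite{BB96}).

\begin{lemma}\label{avg}
There is a constant $\Lambda$ such that $\Omega_0=\{\|F\|\le\Lambda\}$ has probability at least $1-e^{-cm}$. Let $\E$ be the expectation conditional on any $\Omega\subset\Omega_0$ with $\mathbb P(\Omega)\ge1-e^{-\sqrt m}$. Then for every fixed $M\times M$ matrix $Y$,
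\begin{gather}
\|\E F\|_2\le N^{-5},\qquad \|\E FYF\|_2\le N^{-5}\|Y\|_2,\label{hol}\\
\|\E FYF^*\|_2+\|\E F^*YF\|_2\le C\big(m^{-1}\|Y\|_2+m^{-1/2}|\Tr Y|\big).\label{HF}
\end{gather}
\end{lemma}

\begin{proof}
The COE is invariant under $U\mapsto QUQ^T$. For the first claim we may thus assume, by the Takagi factorization, that $D$ is diagonal with entries in $[0,1]$. Put $T=(1-D^2)^{1/2}$, so that $\|T\|_2^2\ge cM$ by (\ref{gam}).

Let $t$ be a small constant, and let $\mathcal L$ be the spectral subspace of $U$ for eigenvalues within $t$ of $1$. Apply (\ref{conc}) to a Lipschitz function of the eigenvalues which dominates their number in this arc. This gives $\dim\mathcal L\le2tM$ with probability $1-e^{-cM}$. The eigenvectors of $U$ can be taken real. Given its dimension, $\mathcal L$ is therefore distributed as the complex span of the columns of a real Gaussian matrix $\Gamma$. For small $t$, Bernstein's inequality and a net of size $9^{2tM}$ show that $\|\Gamma\|\le3\sqrt M$ and $\Gamma^TT^2\Gamma\ge\frac12\|T\|_2^2$, with probability $1-e^{-cM}$. Hence $\|Tw\|\ge c\|w\|$ on $\mathcal L$.

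Now let $v$ be a unit vector with $\|(U^*-D)v\|=\epsilon\le1$. Then $\|Dv\|\ge1-\epsilon$, so $\|(1-D)v\|\le\|Tv\|\le\sqrt{2\epsilon}$. It follows that $\|(U^*-1)v\|\le3\sqrt\epsilon$, and $v$ is within $3\sqrt\epsilon/t$ of $\mathcal L$. Thus $\sqrt{2\epsilon}\ge c-C\sqrt\epsilon$, which bounds $\epsilon$ from below.

For the averages, replace $D$ by $(1-N^{-10})D$. This changes $F$ by $O(N^{-10})$ on $\Omega_0$, and makes $\|F\|\le N^{10}$ everywhere. The conditioning may then be inserted or removed with negligible error. The Neumann series and the invariance under $U\mapsto e^{i\theta}U$ give $\E F=\E FYF=0$, which proves (\ref{hol}).

Let $Z=FYF^*$. By invariance, the derivative of $Z$ along $\delta U=AU+UA^T$ has mean zero for anti-Hermitian $A$. As $F^*=(U-D^*)^{-1}$, this derivative is
\[
FU^*AZ+FA^TU^*Z-ZAUF^*-ZUA^TF^* .
\]
It is complex linear in $A$, so its mean vanishes for all $A$. Take $A$ to be the matrix unit in position $(i,j)$, take the entry $(i,k)$, and sum over $i$. Since $FU^*=1+FD$ and $UF^*=1+D^*F^*$, we obtain
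\[
\E\big[(M+\Tr FD)Z-(\Tr Z)(1+D^*F^*)\big]=\E\big[(ZU)^TF^*-F^TU^*Z\big].
\]
The right side is $O(\|Y\|_2)$ in Hilbert--Schmidt norm. The variable $\Tr FD$ has mean zero and variance $O(1)$. The variance of $\Tr Z$ is $O(\|Y\|_2^2/M)$, while $D^*F^*$ has mean zero and Hilbert--Schmidt norm $O(\sqrt M)$. With $a=\E\Tr Z/M$ we conclude that
\[
\|\E Z-a\|_2\le C\|Y\|_2/M .
\]
To find $a$, use $U^*F=1+DF$:
\[
Ma=\E\Tr(1+DF)Y(1+DF)^*=\Tr Y+a\|D\|_2^2+O(\|Y\|_2/\sqrt M).
\]
By (\ref{gam}), $\sqrt M|a|\le C(|\Tr Y|/\sqrt M+\|Y\|_2/M)$. This bounds the first term of (\ref{HF}). The second follows by complex conjugation, since $F$ is symmetric.
\end{proof}

\subsection{The change in the network}

Define the local energies
\[
e_x(J)=\|JP_x\|_2^2+\|P_xSJ\|_2^2,\qquad
w_x(\phi)=\sum_y\kappa_{xy}(\phi_x-\phi_y)^2+\cE(\phi)/N .
\]
Since $J_\phi=S^*[S,\phi]$, we have $e_x(J_\phi)\le2w_x(\phi)$. Also
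\begin{equation}\label{sum}
\sum_xe_x(J)=2\|J\|_2^2,\qquad\sum_xw_x(\phi)\le3\cE(\phi).
\end{equation}

Let $\cH$ be the space of real $\phi$ with $\phi_o=0$ which are harmonic at $x$, that is $\sum_y\kappa_{xy}(\phi_y-\phi_x)=0$. Give it the inner product $\langle\cdot,\cdot\rangle=\cE(\cdot,\cdot)$, with norm $|\cdot|$. By restriction, $\cH$ is identified with the space of all functions on the remaining sites which vanish at $o$. For Hermitian $J$ define $\rho_J\in\cH$, and define an operator $\sT$ on $\cH$, by
\[
\langle\phi,\rho_J\rangle=\Tr\phi\Psi^*J\Psi-\Tr\phi J,\qquad \sT\psi=\rho_{J_\psi}.
\]
By (\ref{ward}), the new Dirichlet form is $\cE'(\phi,\psi)=\langle\phi,(1+\sT)\psi\rangle$.

\begin{lemma}\label{net}
The event $\Omega_x=\{\|F\|\le\Lambda,\ \|\sT\|\le m^{-1/2}\}$ has probability at least $1-e^{-\sqrt m}$. With $\E_x$ the expectation conditional on $\Omega_x$,
\begin{equation}\label{rho}
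|\E_x\langle\phi,\rho_J\rangle|\le\frac Cm\sqrt{e_x(J)w_x(\phi)},\qquad
\E_x|\rho_J|^2\le\frac{C\log N}{m^2}\,e_x(J).
\end{equation}
\end{lemma}

\begin{proof}
Write $\phi$ as the sum of the constant $\phi_x$ and a function vanishing at $x$. By (\ref{ward}),
\[
\langle\phi,\rho_J\rangle=2\re\Tr(F\,PS\phi JP)+\Tr(FYF^*\,PJP),\qquad Y=PS(\phi-\phi_x)S^*P .
\]
Harmonicity says exactly that $\Tr Y=0$. Moreover $\|Y\|_2^2\le w_x(\phi)$, and $\|\phi\|_\infty^2\le R\,\cE(\phi)\le Nw_x(\phi)$. Lemma \ref{avg} now gives the first bound in (\ref{rho}), for any event $\Omega$ allowed in that lemma.

On $\Omega_0$ the same expression is Lipschitz in $U$, with constant $C\|\phi\|_\infty\sqrt{e_x(J)}$. Its variance is thus at most $C\|\phi\|_\infty^2e_x(J)/m$. Now $|\rho_J|^2$ is the mean of $\langle\phi,\rho_J\rangle^2$ over a standard Gaussian vector $\phi\in\cH$. Each difference $\phi_y-\phi_z$ has variance at most $R$. Hence $w_x(\phi)$ has mean $O(1)$, and $\|\phi\|_\infty^2$ has mean $O(m^{-1}\log N)$. This gives the second bound, again for any allowed $\Omega$.

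Take $\Omega=\Omega_0$ and $J=J_\psi$, and average over a second standard Gaussian vector $\psi$. We find that $\|\sT\|_2$ has mean square $O(m^{-2}\log N)$, and Lipschitz constant $O(\sqrt{m^{-1}\log N})$ on $\Omega_0$. By (\ref{conc}) it exceeds $m^{-1/2}$ with probability at most $Ce^{-cm/\log N}$. So $\Omega_x$ is an allowed event.
\end{proof}

To follow a perturbation $J$ we must control its currents $q_y=\Tr P_yJ$, $y\ne o$. Let $\mathsf L$ be the matrix of $\cE$ on functions vanishing at $o$, and put
\[
\cP(J)=q^*\mathsf L^{-1}q,\qquad \tn J^2=\|J\|_2^2+\sqrt m\,\cP(J).
\]
This norm is always computed in the network on which $J$ acts. If $J_1,J_2$ are Hermitian, then $\tn{J_1+iJ_2}^2=\tn{J_1}^2+\tn{J_2}^2$. Since $\|\mathsf L\|\le4m$ and the entries of $\mathsf L^{-1}$ are bounded by $R$,
\begin{equation}\label{triv}
\sum_{y\ne o}|q_y|^2\le4\sqrt m\,\tn J^2,\qquad \tn J\le\|J\|_2+Cm^{-1/4}\|J\|_1 .
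\end{equation}
On $\Omega_x$ we have $R'\le2R$, so (\ref{triv}) holds for $S'$ as well.

\begin{prop}\label{step}
The following bounds hold, with sums taken over $x\ne o$.
\begin{itemize}
\item[\rm(a)] If $o\in\cB$, $v$ is a non-constant function on $\cB$, and $\nu=\pm\sqrt m$, then
\[
\sum_{x\notin\cB}\big(\E_x(\cC'(v)/\cC(v))^\nu-1\big)\le C .
\]
\item[\rm(b)] For any matrices $J_1,J_2$, and $Z=J_1\Xi J_2$,
\[
\sum_x\E_x\big(\|Z\|_2+\tn{\Psi^*Z\Psi}+|\Tr\Psi^*Z\Psi|\big)\le Cm^{-1/4}\tn{J_1}\,\tn{J_2}.
\]
\item[\rm(c)] For any $J$, the increment $\theta=\Tr\Psi^*J\Psi-\Tr J$ satisfies
\[
|\E_x\theta|\le CN^{-5}\|J\|_2,\qquad \sum_x\E_x|\theta|^2\le C\|J\|_2^2/m .
\]
\item[\rm(d)] For any $J$, $\ \sum_x\big(\E_x\tn{\Psi^*J\Psi}-\tn J\big)\le Cm^{-1/4}\tn J$.
\end{itemize}
\end{prop}

\begin{proof}
(a) We may assume $v_o=0$. The minimizer $\phi$ lies in $\cH$, and it is orthogonal to the functions $\chi\in\cH$ which vanish on $\cB$. Therefore
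\[
\cC'-\cC=\langle\phi,\sT\phi\rangle+\min_\chi\big(2\langle\chi,\sT\phi\rangle+\langle\chi,(1+\sT)\chi\rangle\big)
=\langle\phi,\sT\phi\rangle+O(|\sT\phi|^2).
\]
Put $\eta=\cC'/\cC-1$, so that $|\eta|\le\|\sT\|\le m^{-1/2}$. By (\ref{rho}), both $|\E_x\eta|$ and $\E_x\eta^2$ are at most $Cw_x(\phi)/(m\cC)$. Taylor's formula gives $\E_x(1+\eta)^\nu\le1+Cw_x(\phi)/\cC$, and (\ref{sum}) completes the proof.

(b) Write $Z=AFB$ with $A=J_1P$ and $B=PSJ_2$. By (\ref{sum}), $\sum_x\|A\|_2\|B\|_2\le2\|J_1\|_2\|J_2\|_2$. We have $\|Z\|_1\le\Lambda\|A\|_2\|B\|_2$, and (\ref{HF}) with $Y=BB^*$ gives
\[
\E_x\|Z\|_2^2\le Cm^{-1/2}\|A\|_2^2\|B\|_2^2 .
\]
With (\ref{triv}) this bounds the first two terms. For the third, (\ref{ward}) gives
\[
\Tr\Psi^*Z\Psi=\Tr(FBA)+\Tr(FSAFB)+\Tr(F^*AFBS^*).
\]
Each trace has Lipschitz constant $C\|A\|_2\|B\|_2$, and so standard deviation at most $Cm^{-1/2}\|A\|_2\|B\|_2$. The first two means are negligible by (\ref{hol}). By (\ref{HF}) the last is at most $Cm^{-1/2}(\|A\|_2+|\Tr P_xJ_1|)\|B\|_2$. Sum over $x$ using the Cauchy--Schwarz inequality and (\ref{triv}).

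(c) It suffices to take $J$ Hermitian. Then $\theta=2\re\Tr(F\,PSJP)$, and we apply (\ref{hol}), (\ref{conc}) and (\ref{sum}).

(d) It suffices to prove the inequality with all norms squared, and for Hermitian $J$. Put $\hat J=\Psi^*J\Psi$. By (\ref{ward}),
\begin{equation}\label{square}
\hat J^2=\Psi^*\big(J^2+J\Xi J+(J\Xi J)^*\big)\Psi .
\end{equation}
Taking traces and using (b) and (c) gives $\sum_x(\E_x\|\hat J\|_2^2-\|J\|_2^2)\le Cm^{-1/4}\tn J^2$.

Next let $\psi=\mathsf L^{-1}q$, so that $\cP(J)=\cE(\psi)$. Let $\phi\in\cH$ agree with $\psi$ away from $x$. It is the orthogonal projection of $\psi$ onto $\cH$, and we have $|\phi|^2\le\cP(J)$ and $w_x(\phi)\le w_x(\psi)$. For $\chi\in\cH$ we have $\Tr\chi\hat J=\langle\chi,\phi+\rho_J\rangle$. Hence
\begin{align*}
\cP'(\hat J)&=\langle\phi+\rho_J,(1+\sT)^{-1}(\phi+\rho_J)\rangle\\
&=|\phi|^2+2\langle\phi,\rho_J\rangle-\langle\phi,\sT\phi\rangle+O(|\rho_J-\sT\phi|^2).
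\end{align*}
By (\ref{rho}), $\E_x\cP'(\hat J)-\cP(J)\le C(e_x(J)+w_x(\psi))/m$. Multiplying by $\sqrt m$ and summing over $x$ gives at most $Cm^{-1/2}\tn J^2$.
\end{proof}

\section{Ohm's law and the reduction to one site}

We now close the sites in a uniformly random order. When $k$ sites remain to be closed, the next one is uniform among them, so each sum in Proposition \ref{step} is divided by $k$.

\begin{thm}\label{ohm}
Let $S$ be metallic, and let $v$ be a function on a non-empty set of sites $\cB$. Close all other sites with independent COE matrices, and let $S_*$ be the result. Then, with probability at least $1-e^{-m^{1/4}/2}$,
\[
\frac12\sum_{x,y\in\cB}\|P_xS_*P_y\|_2^2\,(v_x-v_y)^2=\big(1+O(m^{-1/4})\big)\,\cC(v).
\]
\end{thm}

\begin{proof}
We may assume that $v$ is non-constant and, by Lemma \ref{sub}, that (\ref{stand}) holds. Choose the root in $\cB$. For each open site $y\ne o$ put $\cC_y=\min\{\cE(\phi):\phi_o=0,\ \phi_y=1\}$, and freeze its value when $y$ is about to be closed. Stop the process if some $\cC_y$ falls below half its initial value. Until then $R\le4\max_y\cC_y^{-1}\le8C_0/m$, so Section 3 applies. Condition each step on its event $\Omega_x$. This changes the law of the process by at most $Ne^{-\sqrt m}$ in total variation.

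Let $\cC$ be $\cC(v)$ or one of the $\cC_y$. By Proposition \ref{step}(a), a step multiplies the conditional mean of $\cC^{\pm\sqrt m}$ by at most $1+C/k$. The product of these factors is at most $N^C$. By Markov's inequality, $\log\cC$ ends within $m^{-1/4}$ of its initial value, except with probability $2N^Ce^{-m^{1/4}}$. Take a union bound over the at most $N$ quantities $\cC$. Outside the exceptional event the process was not stopped, and the final value of $\cC(v)$ is the left side of the claim.
\end{proof}

When $v$ takes the values 0 and 1, the left side is the Landauer conductance between two leads, and $\cC(v)$ is the conductance of the classical network. No assumption is made on the geometry. On the square lattice, Theorem \ref{ohm} gives Ohmic conduction at all lengths up to $\exp(W^{1/6})$.

Next we carry along a perturbation depending analytically on a spectral parameter $\zeta$.

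\begin{prop}\label{red}
Let $N\to\infty$, let $S$ satisfy (\ref{stand}), and fix $b>0$. Let $J(\zeta)=K+Z(\zeta)$, where
\begin{itemize}
\item[\rm(i)] $K$ is Hermitian, $SK$ is anti-symmetric, and $\Tr P_xK=0$ for all $x$;
\item[\rm(ii)] $\|K\|_2=O(1)$ and $\|K\|\to0$;
\item[\rm(iii)] $Z$ is analytic for $|\zeta|\le4b$, and there $\|Z\|_1=O(1)$ and $\|Z\|_2\to0$ uniformly.
\end{itemize}
Let $\mathcal U=\bigoplus U_x$ have independent COE blocks. Then there are matrices $S_*,K_*,Z_*(\zeta)$ on site $o$, independent of $U_o$, with the following properties. The matrix $S_*$ is symmetric and unitary, $K_*$ is Hermitian, and $S_*K_*$ is anti-symmetric. With probability tending to one, $Z_*$ is analytic and
\[
\det\big(1-\mathcal US(1+J(\zeta))\big)\qquad\text{and}\qquad\det\big(1-U_oS_*(1+K_*+Z_*(\zeta))\big)
\]
have the same zeros in $|\zeta|\le b$. In probability, and uniformly on that disc,
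\begin{equation}\label{cons}
\|K_*\|\to0,\qquad\Tr K_*^2-\Tr K^2\to0,\qquad\|Z_*\|_2\to0,\qquad\Tr Z_*-\Tr Z\to0 .
\end{equation}
\end{prop}

\begin{proof}
Close all sites except $o$, stopping and conditioning as in the last proof. At each step replace $J$ by (\ref{J}) and $K$ by $\Psi^*K\Psi$, and put $Z=J-K$. The symmetries of $S_*$ and $K_*$ follow from Lemma \ref{alg}.

Extend each matrix norm to power series by $\|\sum_jJ^{(j)}\zeta^j\|=\sum_j(2b)^j\|J^{(j)}\|$. The usual inequalities for products remain valid. So do parts (b) and (d) of Proposition \ref{step}, applied to each coefficient. By (\ref{triv}) and Cauchy's estimates, initially
\[
\tn K=O(1),\qquad\tn{K^2}\to0,\qquad\tn Z\to0 .
\]
Fix a large constant $\Theta$, and stop also when $\tn K+\tn{K^2}+\tn Z$ exceeds $\Theta$.

Before stopping, $\|(\Xi J)^2\|\le\Lambda\|J\Xi J\|_2$. By (b), this exceeds $1/2$ with conditional probability at most $C_\Theta m^{-1/4}/k$. These probabilities sum to $o(1)$. At such a step we may therefore redefine $J'$ to be $\Psi^*J\Psi$. At every other step,
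\[
(1-\Xi J)^{-1}=(1+\Xi J)\big(1-(\Xi J)^2\big)^{-1}
\]
is a power series of norm at most $C_\Theta$. By the Schur complement formula, the determinant in the statement then loses only the factor $\det(1-UD)\det(1-\Xi J)$, which has no zeros. Moreover
\[
Z'=\Psi^*Z\Psi+\Psi^*J\Xi J\Psi+\Psi^*(J\Xi J)\,\Xi J(1-\Xi J)^{-1}\Psi ,
\]
and the last term has trace norm at most $C_\Theta\|J\Xi J\|_2$.

Let $T$ be any of $K$, $K^2$ and $Z$. By this formula, (\ref{square}) and (b),
\[
T'=\Psi^*T\Psi+\Delta,\qquad\E\big(\tn\Delta+|\Tr\Delta|\big)\le C_\Theta m^{-1/4}/k ,
\]
where the expectation is conditional on the past. By (d), the mean of $\tn T$ grows over the whole stopped process by at most $C_\Theta m^{-1/4}\log N=o(1)$.

Now fix $\zeta$ with $|\zeta|\le2b$. By (c), the increments $\Tr\Psi^*T\Psi-\Tr T$ have negligible conditional means, and their conditional variances sum to at most $C_\Theta m^{-1}\log N$. So the total change of $\Tr T(\zeta)$ tends to zero in $L^1$, uniformly in $\zeta$. Cauchy's formula bounds its supremum over $|\zeta|\le b$ in the same way. Since $\|K\|^2\le\|K^2\|_2$, this proves (\ref{cons}) for the stopped process.

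By Markov's inequality the probability of stopping is at most $C/\Theta+o(1)$, with $C$ independent of $\Theta$. Let $N\to\infty$ and then $\Theta\to\infty$.
\end{proof}

\section{Asymptotic properties of the eigenvalues}

\subsection{The last site}

We show that the last site and the Gaussian ensemble (\ref{X}) lead to the same random entire function. The representation of a Lorentzian matrix as a sum of Gaussian rank one matrices, used below, is the real analogue of one in \cite{OV96,BO01}.

Let $\mathcal Y$ be the completion of the finitely supported complex sequences in the norm $(\sum|y_j|^{3/2})^{2/3}+|\sum y_j|$. We also regard a sequence $y$ as a diagonal matrix. For an infinite array $\cA$, write $\cA_I$ for the principal submatrix on an index set $I$.

\begin{lemma}\label{exch}
Let the law of $\cA$ be invariant under simultaneous permutations of rows and columns, and suppose that $\E|\det\cA_I|^2\le(C_1k)^k$ whenever $|I|=k$. Then $y\mapsto\det(1+y\cA)$ extends to a map from $\mathcal Y$ to $L^2$. It is bounded and Lipschitz on each ball, with constants depending only on the radius and on $C_1$.
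\end{lemma}

\begin{proof}
The part of degree $k$ is $f_k=\sum_{|I|=k}y_I\det\cA_I$, where $y_I=\prod_{j\in I}y_j$. The mean of $\det\cA_I\,\overline{\det\cA_{I'}}$ depends only on $|I\cap I'|$. By binomial inversion it equals $\sum_l\binom{|I\cap I'|}l\mu_l$, with $|\mu_l|\le2^l(C_1k)^k$. Therefore
\[
\E|f_k|^2=\sum_{l=0}^k\mu_l\sum_{|I|=l}|y_I|^2\,\Big|[w^{k-l}]\prod_{j\notin I}(1+wy_j)\Big|^2 ,
\]
where $[w^n]$ extracts a coefficient.

Let $y$ lie in a fixed ball, and put $t=k^{2/3}$. We have $|1+u|\le\exp(\re u+2|u|^{3/2})$, and H\"older's inequality gives $t\sum_{j\in I}|y_j|\le Ck$. So the product is at most $C^k$ on $|w|=t$, and its coefficient is at most $C^kt^{l-k}$. Similarly,
\[
\sum_{|I|=l}|y_I|^2\le t^{-2l}\prod_j(1+t^2|y_j|^2)\le C^kt^{-2l}.
\]
Hence $\E|f_k|^2\le C^kk^{-k/3}$, which gives boundedness. Cauchy's estimate along complex lines gives the Lipschitz bound.
\end{proof}

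\begin{prop}\label{last}
Let $V$ be Lorentzian of size $M\to\infty$. Let $A$ be real and anti-symmetric, with $\|A\|\to0$ and $\|A\|_2^2\to\alpha^2/2$. Let $B(\zeta)$ be analytic, with $\|B(\zeta)-A\|_2\to0$ and $\Tr B(\zeta)\to\pi\zeta$ uniformly on $|\zeta|<b$. If $A$ and $B$ are non-random, then the zeros of $\det(1+VB(\zeta))$ converge in distribution to $\mathcal F_\alpha$ in this disc.
\end{prop}

\begin{proof}
We first compare two random elements of $\mathcal Y$. For (\ref{X}) of size $n$, let $\pi x_j$ be the eigenvalues of $\sqrt{n(1+\tau)}X_{\rm s}$, and put $y_j=-1/(\pi x_j)$. For the COE of size $n$, let $2\pi x_j/n\in(-\pi,\pi)$ be the eigenangles, and put $y_j=-n^{-1}\cot(\pi x_j/n)$. In the second case the $ny_j$ are the eigenvalues of a Lorentzian matrix. In both cases we order the points by $|x_j|$.

Both processes $\{x_j\}$ converge to $\mathcal F_0$, and both are invariant under reflection. By \cite{NV21}, their number of points in an interval of length $t\ge2$ has mean $O(t)$ and variance $O(\log t)$, uniformly in $n$. In both cases $y_j$ is an odd function of $x_j$, with derivative $O(x_j^{-2})$, which vanishes at the ends of the range. Integration by parts gives
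\[
\E\sum_{|x_j|>T}|y_j|^{3/2}\le CT^{-1/2},\qquad
\E\Big|\sum_{|x_j|>T}y_j\Big|\le C\int_T^\infty\frac{\sqrt{\log t}}{t^2}\,dt .
\]
So both sequences converge in distribution in $\mathcal Y$ to the same element $y^\infty$. It is the limit in probability, as $T\to\infty$, of the sequences $(-1/(\pi x_j))_{|x_j|\le T}$ formed from $\mathcal F_0$.

Let $G$ be an independent infinite anti-symmetric array of standard Gaussians, and let $\xi_j$ be independent standard Gaussian vectors in $\mathbb R^M$. Consider the arrays
\[
\cA^\infty(\zeta)=\pi\zeta+\frac\alpha{\sqrt2}G,\qquad\cA^M(\zeta)=\big(\xi_i^TB(\zeta)\xi_j\big)_{i,j\ge1}.
\]
We claim that they satisfy Lemma \ref{exch}, uniformly in $M$ and $\zeta$. Since $|\det\cA_I|^2\le(\|\cA_I\|_2^2/k)^k$, it is enough that $\|\cA_I\|_2$ be $O(k)$ in $L^{2k}$. This is clear for $\cA^\infty$.

For $\cA^M$, put $\Gamma=(\xi_1,\dots,\xi_k)$ and let $\tilde\Gamma$ be an independent copy. The mean of $\Gamma^TB\Gamma$ is $\Tr B$ times the identity. By Jensen's inequality, the centred part is dominated in $L^{2k}$ by $\Gamma^TB\Gamma-\tilde\Gamma^TB\tilde\Gamma$, which has the law of $\Gamma^TB\tilde\Gamma+\tilde\Gamma^TB\Gamma$. For any fixed $Y$, the $L^{2k}$ norm of $\|Y\Gamma\|_2$ is at most $C\sqrt k\|Y\|_2$. Using this twice proves the claim.

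Integrating the bounds of Lemma \ref{exch} over $\zeta$, we see that $\det(1+y\cA(\zeta))$ is a random analytic function for each $y\in\mathcal Y$. Its law is continuous in $y$, uniformly over these arrays. Define
\[
f(\zeta)=\det\big(1+y^\infty\cA^\infty(\zeta)\big).
\]
In the eigenbasis of $X_{\rm s}$, the function $\det(\sqrt nX-\pi\zeta)/\prod_j\pi x_j$ has the law of $\det(1+y\cA^\infty(\zeta))$. It therefore converges in distribution to $f$.

Now fix $M$, take $y$ from the COE of size $n$, and put $\Gamma=(\xi_1,\dots,\xi_n)$. The matrix $(\Gamma\Gamma^T)^{-1/2}\Gamma$ is distributed as $M$ rows of a Haar orthogonal matrix, and $\Gamma\Gamma^T/n\to1$. Principal submatrices of Lorentzian matrices are Lorentzian, so $\Gamma y\Gamma^T\to V$ in distribution as $n\to\infty$. Since $\det(1+\Gamma y\Gamma^TB)=\det(1+y\cA^M)$, the function $\det(1+VB)$ has the law of $\det(1+y^\infty\cA^M)$.

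Let $M\to\infty$. In $L^2$, and uniformly in $\zeta$, we have $\xi_i^TB\xi_j=\pi\zeta\delta_{ij}+\xi_i^TA\xi_j+o(1)$. The variables $\xi_i^TA\xi_j$ with $i<j$ are uncorrelated, with variance $\|A\|_2^2$. Any finite linear combination of them is a centred Gaussian quadratic form whose matrix has norm $O(\|A\|)$, so it is asymptotically normal. Thus finite blocks of $\cA^M$ converge to those of $\cA^\infty$. Approximating $y^\infty$ by finitely supported sequences shows that $\det(1+VB)\to f$ in distribution.

By Hurwitz's theorem it remains to show that $f(0)\ne0$ almost surely. For $\alpha=0$ we have $f(0)=1$. For $\alpha>0$, condition on $y^\infty$. Then $f(0)$ is a polynomial in $G_{12},G_{34},\dots,G_{2k-1,2k}$, of degree at most two in each. Its top coefficient is $(\alpha^2/2)^ky_1\cdots y_{2k}f^{(k)}$, where $f^{(k)}$ is $f(0)$ with $y_1,\dots,y_{2k}$ removed. This holds for finitely supported $y$ and passes to $L^2$ limits. Hence $\mathbb P(f(0)=0)\le\mathbb P(f^{(k)}=0)$. Let $2k$ be the number of points with $|x_j|\le T$, rounded up to an even number. As $T\to\infty$ the remainder of $y^\infty$ tends to zero in $\mathcal Y$, so $f^{(k)}\to1$ in probability.
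\end{proof}

\subsection{Local statistics of the Hatano--Nelson model}

We can now prove Efetov's prediction for the Hamiltonian (\ref{H}).

\begin{thm}\label{main}
Fix $d\ge1$, $\lambda>0$ and $E\in\mathbb R$. Let $L\to\infty$, let $W$ satisfy (\ref{W}), and suppose that $N|g|^2\to h^2\in[0,\infty)$. If $z_1,\dots,z_N$ are the eigenvalues of $H$, then
\[
\big\{N\varrho(E)(z_j-E)\big\}_{j=1,\dots,N}\longrightarrow\mathcal F_\alpha,\qquad\alpha^2=h^2\sigma(E),
\]
in distribution for the vague topology on $\mathbb C$. The real eigenvalues converge to the real points of $\mathcal F_\alpha$. In particular, for $g=0$ the local statistics are those of the GOE.
\end{thm}

\begin{proof}
We first check that $S=s(H^0_0-E)$ is metallic with $m=\lfloor W/r_L\rfloor$. Since $\log N\le C\log L+\log m$, (\ref{W}) gives $m\ge c\log^5N$. The function $k\mapsto s(\varepsilon(k)-E)$ has no non-zero period on the torus, because $s$ is injective and $\varepsilon$ has a unique maximum. The support of its Fourier coefficients therefore contains a finite set generating $\mathbb Z^d$. For $a$ in this set and large $L$ we have $\kappa_{x,x+a}\ge cW$. It follows that $\kappa_{xx}\le(1-c)W$ and that
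\[
\cE(\phi)\ge cW\sum_{x,j}(\phi_{x+\mathbf e_j}-\phi_x)^2 .
\]
The resistances of the nearest neighbour torus are $O(r_L)$ \cite{LP17}. So $R\le C/m$.

Next put $z=E+\zeta/(N\varrho)$, and define $J(\zeta)$ by $s(H^0_g-z)=S(1+J(\zeta))$. All these matrices are Fourier multipliers. The symbol of $H_g^0$ is
\[
\varepsilon(k-ig)=\varepsilon-i\,\partial\varepsilon-\tfrac12\partial^2\varepsilon+O(N^{-3/2}),\qquad\partial=g\cdot\nabla_k .
\]
Write $s(t)=e^{i\vartheta(t)}$, so that $\vartheta'(t)=2\lambda/(t^2+\lambda^2)$, and put $\omega(k)=\vartheta(\varepsilon(k)-E)$. For bounded $\zeta$, Taylor's formula gives
\begin{equation}\label{symb}
\log(1+J)=\partial\omega-\frac i2\partial^2\omega-\frac{i\zeta}{N\varrho}\,\vartheta'(\varepsilon-E)+O(N^{-3/2}).
\end{equation}

Let $K$ be the multiplier $\partial\omega$, and let $Z=J-K$. The symbol of $K$ is real and odd. Hence $K$ is Hermitian, $SK$ is anti-symmetric, and $P_xKP_x=0$. Also $\|K\|=O(N^{-1/2})$ and $\|Z\|=O(N^{-1})$. The trace of a multiplier is $N$ times a Riemann sum. The function $\partial^2\omega$ has integral zero, and $\vartheta'(\varepsilon-E)$ has integral $2\pi\varrho$. By (\ref{drude}) and (\ref{symb}),
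\begin{equation}\label{traces}
\Tr K^2\to2h^2\sigma(E)=2\alpha^2,\qquad\Tr Z\to\alpha^2-2\pi i\zeta .
\end{equation}

Subdivide the sites as in Lemma \ref{sub}. This replaces $S$ by $Q^TSQ$ and $J$ by $Q^*JQ$, and it preserves all the properties just listed. Fix $b$. By (\ref{sec}) and Proposition \ref{red}, with probability tending to one the rescaled eigenvalues in $|\zeta|<b$ are the zeros of $\det(1-U_oS_*(1+J_*))$, where $J_*=K_*+Z_*$.

Factor $S_*=Q_*^TQ_*$ with $Q_*$ unitary. Replacing $U_o$ by $Q_*U_oQ_*^T$ and $J_*$ by $Q_*J_*Q_*^*$, we may assume that $S_*=1$. Then $K_*$ is Hermitian and anti-symmetric, so $A=iK_*/2$ is real and anti-symmetric. Write $U_o=(V-i)(V+i)^{-1}$, where $V$ is Lorentzian and independent of $J_*$. Then
\[
1-U_o(1+J_*)=i(V+i)^{-1}(1+VB)(2+J_*),\qquad B=iJ_*(2+J_*)^{-1}.
\]
By (\ref{cons}) and (\ref{traces}), the following limits hold in probability, uniformly for $|\zeta|\le b$:
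\[
\|J_*\|\to0,\qquad\|A\|\to0,\qquad\|A\|_2^2\to\alpha^2/2,\qquad\|B-A\|_2\to0,
\]
\[
\Tr B=\frac i2\Tr Z_*-\frac i4\Tr K_*^2+o(1)\to\pi\zeta .
\]
Proposition \ref{last}, applied conditionally on $A$ and $B$, gives convergence to $\mathcal F_\alpha$ in the disc. The radius $b$ was arbitrary.

Finally, the spectrum of $H$ is symmetric under conjugation. A simple real limit point can therefore only be approached by real eigenvalues. With (F1) this proves the statement about real points.
\end{proof}

\subsection{The fraction of real eigenvalues}

Efetov's principal conclusion was that a finite fraction of the spectrum stays real. This follows by integrating Theorem \ref{main} over the energy.

\begin{cor}
Let $L,W,g$ be as in Theorem \ref{main}, and let $N_{\rm r}$ be the number of real eigenvalues of $H$. Then, in $L^1$,
\[
\frac{N_{\rm r}}N\longrightarrow\int_{-\infty}^\infty\varrho(E)\int_0^1e^{-h^2\sigma(E)u^2}\,du\,dE .
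\]
\end{cor}

\begin{proof}
Write the right side as $I=\int\varrho p\,dE$. Let $n_T(E)$ be the number of real eigenvalues in $[E,E+T/N]$, so that $N_{\rm r}/N=T^{-1}\int n_T(E)\,dE$. Then
\[
\E\Big(I-\frac{N_{\rm r}}N\Big)_+\le\int\E\Big(\varrho p-\frac{n_T(E)}T\Big)_+dE .
\]
The integrand is at most $\varrho(E)$. By Theorem \ref{main} and (F2), it tends to zero when $N\to\infty$ and then $T\to\infty$. So the left side tends to zero.

Count the non-real eigenvalues in the same way, by their real parts. Theorem \ref{main}, (F3) and Fatou's lemma give
\[
\liminf\E(1-N_{\rm r}/N)\ge\int\varrho\,(1-p)\,dE=1-I .
\]
Thus $\limsup\E N_{\rm r}/N\le I$, and the two bounds together give convergence in $L^1$.
\end{proof}

\end{document}
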